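\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\V}{\boldsymbol{V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hyp}[1]{$\mathbf{(H_{#1})}$}
\newcommand{\hyps}{$\mathbf{(\overline{H}_s)}$}

\begin{document}

\title{Exact controllability of multi-dimensional semilinear wave equations up to the blow-up threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Lemoine and M\"unch constructed exact controls for $\partial_{tt}y-\Delta y+g(y)=f1_\omega$, under the multiplier condition, when $g'$ grows at most like $\beta\ln^{1/2}|r|$ with $\beta$ small. In dimension $d\ge2$, the best known exponent of the logarithm is $3/2$, whereas blow-up is an obstruction only beyond the exponent $2$. We close this gap on smooth domains: the equation is exactly controllable whenever $|g'(r)|\le\alpha+\beta\ln^2(1+|r|)$, with $\beta$ arbitrary, and more generally under a sharp Osgood condition. The same method gives the exact controllability of defocusing equations, including the cubic one in dimensions two and three, in a time independent of the data. The proof uses sparse high-frequency waves, which the nonlinearity turns into source terms located outside $\omega$. A restarted least-squares algorithm converges to a controlled solution, with order $1+s$ under a H\"older condition of exponent $s$ on $g'$.
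\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^d$, $d\ge2$, be a bounded domain with $C^\infty$ boundary and outward normal $\nu$. Given a nonempty open set $\omega\subset\Omega$ and $T>0$, we put $Q_T:=\Omega\times(0,T)$, $q_T:=\omega\times(0,T)$, $\Sigma_T:=\partial\Omega\times(0,T)$. We study the equation
\begin{equation}\label{NL}
\left\{\begin{aligned}
&\partial_{tt}y-\Delta y+g(y)=f1_\omega&&\text{in }Q_T,\\
&y=0&&\text{on }\Sigma_T,\\
&(y(\cdot,0),\partial_ty(\cdot,0))=(u_0,u_1)&&\text{in }\Omega,
\end{aligned}\right.
\end{equation}
with $g\in C^1(\R)$. It is \emph{exactly controllable in time $T$} if, for all $(u_0,u_1)$ and $(\hat u_0,\hat u_1)$ in $\V:=H^1_0(\Omega)\times L^2(\Omega)$, some $f\in L^2(q_T)$ produces a solution with $(y(\cdot,T),\partial_ty(\cdot,T))=(\hat u_0,\hat u_1)$. We work throughout under the multiplier condition of \cite{Lions}:
\begin{enumerate}[leftmargin=1.5cm]
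\item[\hyp0] For some $x_0\notin\overline\Omega$ and $\eps_0>0$, we have $T>2\max_{\overline\Omega}|x-x_0|$ and $\omega\supset\{x\in\Omega:\operatorname{dist}(x,\Gamma_0)<\eps_0\}$, where $\Gamma_0:=\{x\in\partial\Omega:(x-x_0)\cdot\nu(x)>0\}$.
\end{enumerate}
Our starting point is the following constructive counterpart of a theorem of Fu, Yong and Zhang \cite{FYZ}.

\begin{theorem}[\cite{LM}]\label{thLM}
Let $d\in\{2,3\}$. Assume that $g'$ is uniformly H\"older continuous with exponent $s\in(0,1]$ and that $|g'(r)|\le\alpha+\beta\ln^{1/2}(1+|r|)$ with $\beta$ small enough. Then the least-squares algorithm \eqref{algo} below converges from any initial guess to a controlled pair for \eqref{NL}, with order at least $1+s$ after finitely many iterations.
\end{theorem}

Controls are now known to exist for a growth $|r|\ln^q|r|$ of $g$ with $q<3/2$, see \cite{DZZ} and \cite[Theorem 4.5]{FLZ}. For boundary controls, Claret, Lemoine and M\"unch \cite{CLM} gave a convergent construction for $q<3/2$, and proved existence for $q=3/2$ with a small constant. In dimension one, Zuazua \cite{Z93} reached $q=2$ and observed that blow-up prevents controllability for $q>2$; see \cite{CKL} for iterated logarithms and \cite{MT} for a constructive proof. Whether the same threshold holds in higher dimension is a long-standing question, see \cite{ZZ,DZZ}.

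For defocusing subcritical nonlinearities, controllability is known in a time that depends on the size of the data \cite{DLZ,JL}, or in a fixed time when the low frequencies of the data are small \cite{DL}. The existence of a uniform time, already for $g(r)=r^3$, was asked in \cite{DLZ} and is listed as open in \cite{CKX}.

The results with logarithmic growth balance the size of $g$ against the cost of controlling the wave equation with a potential $A$. Carleman estimates bound this cost by $\exp(C\|A\|_\infty^{2/3})$, which is the origin of the exponent $3/2$, and this bound is optimal for systems in even dimension \cite{DZZ}. We therefore proceed differently, and use only the fact that the cost is bounded on bounded sets of potentials.

Our main result, Theorem \ref{main}, gives exact controllability in time $T$ in every dimension $d\ge2$ when
\begin{equation}\label{log2}
|g'(r)|\le\alpha+\beta\ln^2(1+|r|)\qquad\text{with arbitrary }\alpha,\beta\ge0 .
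\end{equation}
It also covers $g(r)=r\ln^q(2+|r|)$ for every $q\geq0$, and $g(r)=r^3$ for $d\in\{2,3\}$. In all these cases, a restarted version of the algorithm of \cite{LM} converges superlinearly.

The idea is to add to a trajectory $v$ a free wave $w$ of very high frequency, which is large on a sparse set and negligible elsewhere. The local average of $g(v+w)$ is then close to $g(v)+S$, where $S$ does not depend on $v$. By a suitable choice of $w$, the source $S$ can be concentrated near a prescribed point of a light ray whose two ends lie in the control region. It then acts as an additional control. After finitely many such enlargements the control region contains a time slab, and the problem becomes trivial.

Several ingredients come from elsewhere. The use of large auxiliary trajectories is in the spirit of Coron's return method \cite{Coron}. The enlargement of the set of controls by relaxation follows the scheme of Agrachev and Sarychev \cite{AS}. The generation of a mean field by oscillations is classical in nonlinear geometric optics, and is used for inverse problems in \cite{SS}. It also underlies convex integration, see \cite{QZ} for semilinear waves. Superposing wave packets along a Besicovitch set is Fefferman's idea \cite{Fef}, and Lemma \ref{kakeya} adapts the Perron tree in the form given by Keich \cite{Keich}.

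Section \ref{sec:LS} contains a local convergence result for the least-squares algorithm, the relaxation argument and the construction of the waves. Theorem \ref{main} is stated and proved in Section \ref{sec:main}. Section \ref{sec:comments} shows that the growth condition is sharp, treats the remaining subcritical powers in dimension three, and lists the limitations of the result. Appendix \ref{app} is devoted to the linear equation.

\paragraph{Notations.}
We write $z=(x,t)$, $\Box:=\partial_{tt}-\Delta$, $y[t]:=(y(\cdot,t),\partial_ty(\cdot,t))$ and $\|\cdot\|_2:=\|\cdot\|_{L^2(Q_T)}$. The space $L^a(0,T;L^b(\Omega))$ is denoted by $L^aL^b$, and $L^2(\OO)$ is the space of elements of $L^2(Q_T)$ vanishing outside $\OO$. The relation $u\equiv v$ means that $u=v$ a.e.\ in $Q_T\setminus q_T$. Powers of $\T:=\R/2\pi\mathbb Z$ carry their uniform probability measure, and $\langle\cdot\rangle$ is the mean over all the periodic variables.

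A \emph{gauge} is a locally Lipschitz nondecreasing function $L:[0,\infty)\to[1,\infty)$ such that $L(r^2)\le CL(r)$. A gauge grows at most like a power of $\ln r$, and $L(kr^k)\le C_kL(r)$ for every $k\ge1$. We use the following hypotheses.
\begin{enumerate}[leftmargin=1.5cm]
\item[\hyp1] $|g'(r)|\le C(1+|r|)^\kappa$ for some $\kappa\in[0,1)$ with $(d-2)\kappa<2$.
\item[\hyp2] $|g(r)|\le(1+|r|)L(|r|)^2$ for some gauge $L$ with $\int_1^\infty\frac{dr}{rL(r)}=\infty$.
\item[\hyp3] $g$ is odd and $g(r)\ge0$ for large positive $r$.
\item[\hyp4] $g'(r)/|r|^{p-1}$ has a finite positive limit as $|r|\to\infty$, where either $p>1$ and $(d-2)p<d$, or $d=p=3$.
\item[\hyps] $|g'(a+b)-g'(a)|\le C|b|^s(1+|a|+|b|)^{s'}$, where $s\in(0,1]$, $s'\ge0$ and $(d-2)(s+s')\le2$.
\end{enumerate}
Condition \eqref{log2} implies \hyp1 and \hyp2, with $L(r)=C\ln(e+r)$. Under \hyp1, we fix $p\in(1+\kappa,2)$ such that $(d-2)p<d$.

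\section{The least-squares functional and the removable sources}\label{sec:LS}

In this section $g$ satisfies \hyp1 or \hyp4. Since $H^1_0(\Omega)\subset L^{2p}(\Omega)$, the map $y\mapsto g(y)$ is Lipschitz from bounded subsets of $H^1_0(\Omega)$ to $L^2(\Omega)$. Hence \eqref{NL} is locally well posed in $\V$.

\subsection{The least-squares algorithm near an approximate solution}

Consider the Hilbert space
\[
X:=\{y\in C([0,T];H^1_0(\Omega))\cap C^1([0,T];L^2(\Omega)):\Box y\in L^2(Q_T)\},\qquad \|y\|_X^2:=\|y[0]\|_{\V}^2+\|\Box y\|_2^2 ,
\]
its subspace $X_0:=\{y\in X:y[0]=y[T]=0\}$, and $\HH:=X\times L^2(q_T)$. Let $Z:=L^\infty L^{2p}$, except if $d=p=3$, where $Z:=L^\infty L^6\cap L^5L^{10}$. For $d=3$ we recall the Strichartz estimate for the Dirichlet problem \cite{BLP}:
\begin{equation}\label{strich}
\|y\|_{L^5L^{10}}\le C\big(\|y[0]\|_{\V}+\|\Box y\|_{L^1L^2}\big).
\end{equation}
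Thus $X$ and $L^\infty(Q_T)$ embed continuously in $Z$. Moreover,
\begin{equation}\label{compact}
X\text{ embeds compactly in }L^{2p}(Q_T).
\end{equation}
This follows from the theorems of Rellich and Ascoli, together with $\|y\|_{L^6L^6}\le\|y\|_{L^5L^{10}}^{5/6}\|y\|_{L^\infty L^2}^{1/6}$ if $d=p=3$.

We need nonlinearities depending on $z$. Given $K:(0,1]\to(0,\infty)$, let $\mathcal N(K)$ be the set of functions $G(z,r)$, measurable in $z$ and $C^1$ in $r$, such that $G(\cdot,0)\in L^2(Q_T)$, $|G'(z,0)|\le K(1)$ and
\begin{equation}\label{struct}
|G'(z,a+b)-G'(z,a)|\le\eta(1+|a|^{p-1})+K(\eta)|b|^{p-1}\qquad\forall a,b\in\R,\ \eta\in(0,1],
\end{equation}
where $G':=\partial_rG$. In particular $|G'(z,r)|\le(1+K(1))(1+|r|^{p-1})$.

A function $G\in C^1(\R)$ such that $G'(r)/|r|^{p-1}$ has finite limits at $\pm\infty$ belongs to some $\mathcal N(K)$. Indeed, for $\delta=\delta(\eta)$ small, the first term on the right of \eqref{struct} suffices when $|b|\le\delta(1+|a|)$, and the second one suffices otherwise. This applies to $g$ and to $|r|^p$.

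For $G\in\mathcal N(K)$, set $E(y,f):=\frac12\|\Box y+G(\cdot,y)-f1_\omega\|_2^2$. Starting from $(y_0,f_0)\in\HH$, the algorithm of \cite{LM} reads
\begin{equation}\label{algo}
(y_{k+1},f_{k+1})=(y_k,f_k)-\lambda_k(Y_k,F_k),\qquad\lambda_k\in\operatorname*{argmin}_{\lambda\in[0,1]}E\big((y_k,f_k)-\lambda(Y_k,F_k)\big),
\end{equation}
where $(Y_k,F_k)\in X_0\times L^2(q_T)$ is the solution with minimal $\|F_k\|_{L^2(q_T)}$ of
\[
\Box Y_k+G'(\cdot,y_k)Y_k=F_k1_\omega+\big(\Box y_k+G(\cdot,y_k)-f_k1_\omega\big).
\]
This solution exists by Proposition \ref{linear}. We put $e_k:=\sqrt{2E(y_k,f_k)}$.

\begin{prop}\label{local}
Given $K$ and $M$, there exist $\delta,C_0>0$ with the following property. If $G\in\mathcal N(K)$, $\|y_0\|_Z\le M$ and $e_0\le\delta$, then
\[
\|(Y_k,F_k)\|_{\HH}\le C_0e_k,\qquad e_{k+1}\le e_k/2,\qquad e_{k+1}=o(e_k),
\]
and $(y_k,f_k)$ converges to a zero $(y,f)$ of $E$ with $y\in y_0+X_0$ and $\|(y,f)-(y_k,f_k)\|_{\HH}\le2C_0e_k$.
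\end{prop}

\begin{proof}
As long as $\|y_k\|_Z\le M+1$, the potential $G'(\cdot,y_k)$ is bounded in $L^\infty L^q$ with $q=2p/(p-1)>d$, or in $L^\infty L^3\cap L^{5/2}L^5$ if $d=p=3$. Proposition \ref{linear} gives the first inequality. Testing $\lambda=1$ in \eqref{algo}, and using \eqref{struct} and H\"older's inequality, we get
\begin{equation}\label{taylor}
e_{k+1}\le\|G(\cdot,y_k-Y_k)-G(\cdot,y_k)+G'(\cdot,y_k)Y_k\|_2\le C\big(\eta+K(\eta)e_k^{p-1}\big)e_k
\end{equation}
for all $\eta\in(0,1]$, with $C=C(K,M)$. We fix $\eta$, then $\delta$, so that the factor in front of $e_k$ is at most $1/2$. Then $\|y_k-y_0\|_X\le2C_0\delta$, so the bound $\|y_k\|_Z\le M+1$ propagates if $\delta$ is small. The assertions follow.
\end{proof}

It is essential that $\delta$ does not depend on the energy of $y_0$. Apply the proposition to $G-B$ with $B\in L^2(Q_T)$, choosing $f_0$ so as to cancel the residual in $q_T$. For $v\in X$ with $\|v\|_Z\le M$, we obtain
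\begin{equation}\label{correct}
\|\Box v+G(\cdot,v)-B\|_{L^2(Q_T\setminus q_T)}\le\delta(K,M)\ \Longrightarrow\ \exists v'\in v+X_0,\quad\Box v'+G(\cdot,v')\equiv B .
\end{equation}

\subsection{Removable sources and relaxation}

Let $P(y):=\Box y+g(y)$. The set of \emph{removable sources} is
\[
\RR:=\{S\in L^2(Q_T):\ \forall v\in X,\ \exists v'\in v+X_0,\ P(v')\equiv P(v)+S\}.
\]
Adding a constant to $g$ does not change $\RR$. Whenever we study $\RR$, we therefore assume that $g(0)=0$.

\begin{lemma}\label{semigroup}
The set $\RR$ contains $L^2(q_T)$, is stable under addition, and is closed in $L^2(Q_T)$.
\end{lemma}

\begin{proof}
Only closedness needs a proof. Let $S_n\in\RR$ tend to $S$, and let $v\in X$. For $n$ large, \eqref{correct} gives $v'\in v+X_0$ with $P(v')\equiv P(v)+S-S_n$. We then apply the property $S_n\in\RR$ to $v'$.
\end{proof}

We say that a family $(\mu_z)_{z\in Q_T}$ of probability measures on $\R$ is \emph{generated from} an open set $\OO\subset Q_T$ if there is a sequence $w_n\in X_0$, bounded in $L^\infty(Q_T)$, such that
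\[
\Box w_n\to0\ \text{ in }L^2(Q_T\setminus\OO),\qquad\Psi(w_n)\overset{*}{\rightharpoonup}\int\Psi\,d\mu_z\ \text{ in }L^\infty(Q_T)\quad\forall\Psi\in C(\R).
\]
The measures $\mu_z$ are then supported in a fixed compact set.

\begin{prop}\label{relax}
Assume that $L^2(\OO)\subset\RR$, and let $S\in L^2(Q_T)$. Suppose that for every $\eps\in(0,1)$ there is a family $(\mu_z)$ generated from $\OO$ such that
\[
\int|r|^{p-1}d\mu_z(r)\le\eps\ \text{ a.e.},\qquad\Big\|\int g\,d\mu_z-S\Big\|_2\le\eps .
\]
Then $S\in\RR$.
\end{prop}

\begin{proof}
Let $v\in X$ and $G(z,a):=\int g(a+r)\,d\mu_z(r)$. Averaging inequality \eqref{struct} for $g$ shows that $G\in\mathcal N(K')$, with $K'$ independent of $\eps$ and $\mu$. It also gives $|G'(z,a)-g'(a)|\le\eta(1+|a|^{p-1})+K(\eta)\eps$. Integrating in $a$, we get
\[
\|G(\cdot,v)-g(v)-S\|_2\le\eps+C(v)\big(\eta+K(\eta)\eps\big).
\]
We fix $\eta$, then $\eps$, so small that \eqref{correct} provides $v_1\in v+X_0$ with $\Box v_1+G(\cdot,v_1)\equiv P(v)+S$.

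The family $\mu$ is now fixed. Let $(w_n)$ generate it. We claim that
\[
\rho_n:=g(v_1+w_n)-G(\cdot,v_1)\rightharpoonup0\quad\text{in }L^2(Q_T).
\]
This holds by definition if $v_1$ is replaced by a simple function. The claim follows by density, since the maps $u\mapsto g(u+w_n)-G(\cdot,u)$ are Lipschitz from bounded subsets of $L^{2p}(Q_T)$ to $L^2(Q_T)$, uniformly in $n$.

Let $\zeta_n:=-\mathcal L_0\rho_n\in X_0$, where $\mathcal L_0$ is the bounded linear operator of Proposition \ref{linear}, so that $\Box\zeta_n\equiv-\rho_n$. Then $\zeta_n\rightharpoonup0$ in $X$, and $\zeta_n\to0$ in $L^{2p}(Q_T)$ by \eqref{compact}. We have
\[
P(v_1+w_n+\zeta_n)\equiv P(v)+S+1_\OO\Box w_n+\big[1_{Q_T\setminus\OO}\Box w_n+g(v_1+w_n+\zeta_n)-g(v_1+w_n)\big].
\]
The bracket tends to $0$ in $L^2(Q_T)$, while $v_1+w_n+\zeta_n$ is bounded in $Z$. For $n$ large, \eqref{correct} gives $v_2\in v+X_0$ with $P(v_2)\equiv P(v)+S+1_\OO\Box w_n$. Since $-1_\OO\Box w_n\in\RR$, the proof is complete.
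\end{proof}

\subsection{Oscillating beams}\label{sec:beams}

Let $\mathcal U(\sigma)$, $\sigma\in\R$, be the unitary group acting on the elements of $L^2(\T^2)$ with zero mean in $\theta_1$ by
\[
\mathcal U(\sigma)e^{i(k\theta_1+l\theta_2)}=e^{i\sigma l^2/(2k)}e^{i(k\theta_1+l\theta_2)},\qquad k\ne0 .
\]
The set $\WW$ of \emph{profiles} consists of the functions $W(\sigma,\cdot)=\mathcal U(\sigma)W_0$, where $W_0$ is a real trigonometric polynomial with zero mean in $\theta_1$. We are going to attach a family $(\mu_z)$ to each profile.

Fix $\vartheta\in(0,1)$ with $\vartheta T^2>4\max_{\overline\Omega}|x-x_0|^2$, and set
\[
\psi:=|x-x_0|^2-\vartheta(t-T/2)^2,\qquad\OO_c:=\{z\in Q_T:\psi>c\},\qquad\mathcal K:=\{z\in\overline{Q_T\setminus q_T}:\psi\ge0\}.
\]
On $\overline\Omega$, the function $\psi$ is negative for $t\in\{0,T\}$ and positive for $t=T/2$. Moreover,
\begin{equation}\label{spacelike}
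|\nabla\psi|^2-\psi_t^2\ge4(1-\vartheta)|x-x_0|^2\ge c_0>0\quad\text{on }\overline{Q_T}\cap\{\psi\ge0\}.
\end{equation}
In the rest of this subsection, $z_*=(x_*,t_*)$ is a fixed point of $\mathcal K$.

\paragraph{The ray.}
We choose unit vectors $\xi_\pm$ such that, at $z_*$,
\begin{equation}\label{dir}
\psi_t+\xi_-\cdot\nabla\psi\le0\le\psi_t+\xi_+\cdot\nabla\psi .
\end{equation}
If $x_*\in\Omega$, we take $\xi_-=\xi_+$ with equality in \eqref{dir}. This is possible by \eqref{spacelike}, because $d\ge2$.

If $x_*\in\partial\Omega$, then $x_*\notin\Gamma_0$, so $\nabla\psi=\nabla'\psi-b\nu$ with $\nabla'\psi$ tangential and $b\ge0$. We take
\[
\xi':=-\psi_t\nabla'\psi/|\nabla\psi|^2,\qquad\xi_\pm:=\xi'\mp\sqrt{1-|\xi'|^2}\,\nu .
\]
Then $\psi_t+\xi_\pm\cdot\nabla\psi=b\big(b\psi_t/|\nabla\psi|^2\pm\sqrt{1-|\xi'|^2}\big)$. This gives \eqref{dir}, since $|\xi'|^2+b^2\psi_t^2/|\nabla\psi|^4=\psi_t^2/|\nabla\psi|^2<1$.

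In both cases, along the ray through $z_*$ with velocity $\xi_-$ for $t<t_*$ and $\xi_+$ for $t>t_*$,
\begin{equation}\label{convex}
\psi\ge\psi(z_*)+(1-\vartheta)(t-t_*)^2 .
\end{equation}

\paragraph{The phases.}
We describe the case $x_*\in\partial\Omega$, and put $\Sigma:=\partial\Omega\times\R$. If $x_*\in\Omega$, one puts $\Sigma:=\{t=t_*\}$, takes $\gamma=1$ and $\overline{\mathcal V}\subset Q_T$ below, and omits everything that carries the index $+$.

Let $\xi^\perp$ be a unit vector orthogonal to $\xi_-$, and
\[
\varphi_-:=t-x\cdot\xi_-,\qquad\varrho_-:=x\cdot\xi^\perp+\gamma\varphi_-,\qquad\sigma_-:=\tfrac12(t+x\cdot\xi_-)+\gamma\,x\cdot\xi^\perp+\tfrac12\gamma^2\varphi_- .
\]
As $\xi_-\cdot\nu>0$, we can choose $\gamma\in\{1,2\}$ so that $\partial_\nu\varrho_-(z_*)\ne0$. The linear functions $\varphi_-^\alpha:=\varphi_-+\alpha\varrho_-+\frac12\alpha^2\sigma_-$ solve the eikonal equation $(\partial_t\varphi)^2=|\nabla\varphi|^2$ for every $\alpha$. For $|\alpha|$ small, the method of characteristics gives a second solution $\varphi_+^\alpha$ near $z_*$, smooth in $(z,\alpha)$, with $\varphi_+^\alpha=\varphi_-^\alpha$ and $\partial_\nu\varphi^\alpha_+=-\partial_\nu\varphi^\alpha_-$ on $\Sigma$. We write
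\[
\varphi_+^\alpha=\varphi_++\alpha\varrho_++\tfrac12\alpha^2\sigma_++O(\alpha^3).
\]

The \emph{rays} are the integral lines of $\partial_\pm^\alpha:=\partial_t\varphi^\alpha_\pm\,\partial_t-\nabla\varphi^\alpha_\pm\cdot\nabla$. They are straight, and $\partial^0_\pm=\partial_t+\xi_\pm\cdot\nabla$ at $z_*$. Differentiating the eikonal equation in $\alpha$ gives $\partial^0_+\varrho_+=0$, whence $|\partial_t\varrho_+|\le|\nabla\varrho_+|$. Differentiating twice gives
\begin{equation}\label{monotone}
\partial^0_-\sigma_-=1,\qquad\partial^0_+\sigma_+=|\nabla\varrho_+|^2-(\partial_t\varrho_+)^2\ge0 .
\end{equation}

At $z_*$, the differentials $d\varphi_-$ and $d\varphi_+$ have the same nonzero part tangential to $\Sigma$ and opposite nonzero normal parts. They are thus linearly independent, and so are $d\varrho_-$ and $d\varrho_+$ for the same reason. Fix a small ball $\mathcal V$ centred at $z_*$, with $\overline{\mathcal V}\subset\{0<t<T\}$, on which these two properties hold and on which the signed distance to $\Sigma$ has a nonzero derivative along the rays.

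By \eqref{convex} and continuity, there are $\tau>0$ and an open neighbourhood $\Sigma'$ of $z_*$ in $\Sigma$ with the following properties for $|\alpha|$ small. The portions $|t-t_*|\le2\tau$ of the rays issued from $\Sigma'$ stay in a compact subset of $\mathcal V$. Those of their points which lie in $Q_T$ and satisfy $|t-t_*|\ge\tau$ belong to
\[
\OO_*:=\OO_{\psi(z_*)+2\delta_*},\qquad\delta_*:=(1-\vartheta)\tau^2/4 .
\]
Let $\Pi$ be the projection on $\Sigma$ along $\partial^0_-$. We fix an open neighbourhood $U_*\subset\mathcal V$ of $z_*$ on which $\Pi z\in\Sigma'$, $|t-t_*|<\tau$ and $|\psi-\psi(z_*)|<\delta_*$. We also fix a compact interval $J$ containing $0$ and the values of $\sigma_\pm$ on $\mathcal V$.

\paragraph{The amplitudes.}
Let $a\in C_c^\infty(\Sigma';[0,1])$, and solve along the rays
\[
(2\partial^\alpha_\pm+\Box\varphi^\alpha_\pm)A^\alpha_\pm=0,\qquad(2\partial^\alpha_\pm+\Box\varphi^\alpha_\pm)\tilde A^\alpha_\pm=-\Box A_\pm^\alpha,\qquad A^\alpha_\pm|_\Sigma=a,\quad\tilde A^\alpha_\pm|_\Sigma=0 .
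\]
Let $\chi(t)\in[0,1]$ be smooth, equal to $1$ for $|t-t_*|\le\tau$ and supported in $|t-t_*|<2\tau$. We put $A_\pm:=\chi A^0_\pm$, extended by zero. Then $A_-=\chi\cdot(a\circ\Pi)$, and $0\le A_+\le C$ with $C$ independent of $a$.

\begin{lemma}\label{beam}
Let $W\in\WW$, and let $\mu_z$ be the distribution of the function
\[
(\theta,\theta')\in\T^2\times\T^2\longmapsto A_-(z)W(\sigma_-(z),\theta)-A_+(z)W(\sigma_+(z),\theta').
\]
Then $(\mu_z)$ is generated from $\OO_*$.
\end{lemma}

\begin{proof}
The functions $u_\pm^{\alpha,\Lambda}:=e^{i\Lambda\varphi^\alpha_\pm}\big(A_\pm^\alpha+(i\Lambda)^{-1}\tilde A_\pm^\alpha\big)$ coincide on $\Sigma$ and satisfy $\Box u_\pm^{\alpha,\Lambda}=(i\Lambda)^{-1}e^{i\Lambda\varphi_\pm^\alpha}\Box\tilde A_\pm^\alpha$. Let $c_{kl}$ be the Fourier coefficients of $W(0,\cdot)$, and for $n$ large set
\[
w_n:=\chi\,\operatorname{Re}\sum_{k,l}c_{kl}\big(u_-^{l/(kn),\,kn^2}-u_+^{l/(kn),\,kn^2}\big).
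\]
Then $w_n\in X_0$, and $\Box w_n=O(n^{-2})$ on $Q_T\setminus\OO_*$. Since
\[
kn^2\varphi_\pm^{l/(kn)}=kn^2\varphi_\pm+ln\varrho_\pm+\frac{l^2}{2k}\sigma_\pm+O(1/n),
\]
we have, uniformly on $Q_T$,
\[
w_n=A_-W(\sigma_-,n^2\varphi_-,n\varrho_-)-A_+W(\sigma_+,n^2\varphi_+,n\varrho_+)+O(1/n).
\]
For $(k,l,k',l')\ne0$, the function $\exp\big(in^2(k\varphi_-+k'\varphi_+)+in(l\varrho_-+l'\varrho_+)\big)$ tends weakly to $0$ on $\mathcal V$, by the two independence properties and nonstationary phase. This gives the weak limit of $\Psi(w_n)$ for polynomial $\Psi$, hence for continuous $\Psi$.
\end{proof}

We denote the source produced by the profile $W$ by
\[
S_W:=\big\langle g\big(A_-W(\sigma_-,\theta)-A_+W(\sigma_+,\theta')\big)\big\rangle .
\]

\paragraph{Boxes.}
We use $(\Pi,\sigma_-)$ as coordinates. A \emph{box} is a set
\[
\mathcal B=\{z:\Pi z\in\Sigma'',\ \sigma_0<\sigma_-(z)<\sigma_1\}\subset U_*\cap Q_T,
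\]
where $\Sigma''\subset\Sigma'$ is open and, if $x_*\in\partial\Omega$, $\sigma_->\sigma_1$ on $\Sigma''$. In the latter case $\sigma_-(z)<\sigma_-(\Pi z)$ on $U_*\cap Q_T$. In both cases, therefore, all sufficiently small coordinate cubes meeting a given compact subset of $U_*\cap Q_T$ are boxes. Hence every nonnegative element of $L^2(U_*)$ is a limit of finite sums of functions $h1_{\mathcal B}$ with $h>0$.

Since $\sigma_+=\sigma_-$ on $\Sigma$, it follows from \eqref{monotone} that
\begin{equation}\label{after}
\operatorname{supp}a\subset\Sigma''\quad\Longrightarrow\quad\sigma_+>\sigma_1\ \text{ on }Q_T\cap\{A_+\ne0\}.
\end{equation}

\section{Controllability and convergence of a minimizing sequence}\label{sec:main}

Given the initial and final states, let $\A$ be the closed affine subspace of pairs $(y,f)\in\HH$ with $y[0]=(u_0,u_1)$ and $y[T]=(\hat u_0,\hat u_1)$. Fix any dense sequence $(y^j,f^j)_{j\ge0}$ in $\A$; its first term is the initial guess. The \emph{restarted algorithm} runs \eqref{algo}, with $G=g$, from $(y^0,f^0)$. If the run issued from $(y^j,f^j)$ reaches an index $k$ such that
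\begin{equation}\label{test}
e_k+\|(Y_k,F_k)\|_{\HH}>2^{j-k},
\end{equation}
it is abandoned, and a new run is issued from $(y^{j+1},f^{j+1})$.

\begin{theorem}\label{main}
Let $d\ge2$. Assume \hyp0 and one of the following:
\[
\text{\rm(a) \hyp1 and \hyp2;}\qquad\text{\rm(b) \hyp1 and \hyp3;}\qquad\text{\rm(c) \hyp4.}
\]
Then \eqref{NL} is exactly controllable in time $T$.

Moreover, for all initial and final states in $\V$, the restarted algorithm abandons only finitely many runs. Its last run converges strongly to a pair $(y,f)\in\A$ solving \eqref{NL}, with $\|(y,f)-(y_k,f_k)\|_{\HH}\le Ce_k$ and $e_{k+1}=o(e_k)$. If \hyps{} also holds, then $e_{k+1}\le Ce_k^{1+s}$, so the convergence is of order at least $1+s$.
\end{theorem}

Under \hyp1, we call $g$ \emph{asymptotically linear} if $g(r)=br+O(|r|^{p-1})$ at infinity for some $b\in\R$. As $p<2$, this case is elementary. In the other cases the key step is the following enlargement of the control region.

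\begin{prop}\label{enlarge}
Assume either \hyp4, or \hyp1 with $g$ not asymptotically linear. There is a sign $\varsigma\in\{-1,1\}$, depending only on $g$, such that for every $z_*\in\mathcal K$
\[
L^2(\OO_*)\subset\RR\quad\Longrightarrow\quad\varsigma S\in\RR\ \text{ for all nonnegative }S\in L^2(U_*).
\]
Under \hyp4, or if $g$ is odd, both signs have this property.
\end{prop}

By Lemma \ref{semigroup}, it suffices to treat $S=h1_{\mathcal B}$, with $h>0$ and $\mathcal B$ a box. We always take $a$ supported in the base $\Sigma''$ of $\mathcal B$. Section \ref{sec:power} deals with the simpler case \hyp4, and Section \ref{sec:sub} with the case \hyp1. For convex $g$, Jensen's inequality shows that oscillations produce sources of one sign only. This restriction is removed in Section \ref{sec:sign} by means of \hyp2.

\subsection{Proof of Proposition \ref{enlarge} under \hyp4}\label{sec:power}

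Let $g_p(r):=|r|^{p-1}r$, and let $c_g>0$ be the limit of $g/g_p$ at infinity. For $V\in\WW$ and $m\in C(J)$, put
\[
m_V(\sigma):=\langle g_p(V(\sigma,\cdot))\rangle,\qquad S[m]:=c_g\big(A_-^p\,m(\sigma_-)-A_+^p\,m(\sigma_+)\big).
\]

\emph{Step 1: $S[m_V]\in\RR$ for all $V\in\WW$.}
Let $\chi_n$ be the positive multiple of $(1+\cos)^n$ with $\langle\chi_n^p\rangle=1$. It concentrates at the origin, so $\langle\chi_n\rangle$ and $\langle\chi_n^{p-1}\rangle$ tend to $0$. For $N\in\N$, consider the profile
\[
W_n(\sigma,\cdot):=\mathcal U(\sigma)\big[\chi_n(\theta_2)V(0,N^2\theta_1,N\theta_2)\big].
\]
As $N\to\infty$, we have $(Nl+j)^2/(2N^2k)\to l^2/(2k)$ for fixed $j,k,l$. Hence $W_n-\chi_n(\theta_2)V(\sigma,N^2\theta_1,N\theta_2)\to0$ uniformly on $J\times\T^2$. At the same time $(N^2\theta_1,N\theta_2,\theta_2)$ becomes equidistributed in $\T^3$. If $N=N(n)$ is large enough, we may thus compute $S_{W_n}$ and $\langle|W_n|^{p-1}\rangle$, up to a uniform error $1/n$, by replacing $W_n$ with the function $\chi_n(\theta_3)V(\sigma,\theta_1,\theta_2)$ on $\T^3$.

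This gives $\sup_J\langle|W_n|^{p-1}\rangle\to0$. Next, for every $\eta>0$,
\[
|g(r-r')-c_gg_p(r)+c_gg_p(r')|\le\eta(|r|^p+|r'|^p)+C_\eta(|r|+|r'|)+C\big(|r|^{p-1}|r'|+|r||r'|^{p-1}\big).
\]
We apply this to the incoming and reflected waves, which depend on independent periodic variables. The mean of the first term on the right is $O(\eta)$, and the means of the others tend to $0$. Hence $S_{W_n}\to S[m_V]$ uniformly. Lemma \ref{beam} and Proposition \ref{relax} give $S[m_V]\in\RR$.

\emph{Step 2: the functions $m_V$ span a dense subspace of $C(J)$.}
Take
\[
V:=\cos2\theta_1+\cos\theta_2\cos(\theta_1+\sigma/2)\in\WW .
\]
Since $V(\sigma+\pi,\theta_1+\pi/2,\theta_2)=-V(\sigma,\theta_1,\theta_2)$, we have $m_V(\sigma+\pi)=-m_V(\sigma)$.

Let us check that $m_V(0)>0$. The function $\Gamma(r,r'):=\langle g_p(r+r'\cos\theta_2)\rangle$ is odd in $r$ and even in $r'$. For $r>0$ it is strictly increasing in $r'\ge0$, because $g_p'(r+b)>g_p'(r-b)$ for $b>0$. Pairing $\theta_1$ with $\theta_1+\pi/2$, we get
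\[
m_V(0)=\big\langle1_{\{\cos2\theta_1>0\}}\big(\Gamma(\cos2\theta_1,|\cos\theta_1|)-\Gamma(\cos2\theta_1,|\sin\theta_1|)\big)\big\rangle>0 .
\]
So $m_V$ is $2\pi$-periodic and not constant. The closed span of its translates therefore contains $\cos j\sigma$ and $\sin j\sigma$ for some $j\ge1$.

The set $\WW$ is invariant under translations in $\sigma$, and under $V\mapsto V(l^2\sigma/k,k\theta_1,l\theta_2)$ for positive integers $k,l$. The closed span of all the $m_V$ thus contains $\cos\rho\sigma$ and $\sin\rho\sigma$ for every positive rational $\rho$. It is therefore $C(J)$.

\emph{Step 3.}
The family $\{m_V\}$ is stable under multiplication by real numbers. By Lemma \ref{semigroup} and the previous steps, $S[m]\in\RR$ for all $m\in C(J)$. If $m$ is supported in $(\sigma_0,\sigma_1)$, then \eqref{after} gives $S[m]=c_g1_{\mathcal B}\,(a\circ\Pi)^p\,m(\sigma_-)$. Such functions approximate both $h1_{\mathcal B}$ and $-h1_{\mathcal B}$ in $L^2(Q_T)$. \qed

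\subsection{Proof of Proposition \ref{enlarge} under \hyp1}\label{sec:sub}

We first select amplitudes at which $g$ is far from linear.

\begin{lemma}\label{peaks}
Assume that $g$ satisfies \hyp1 and $g(0)=0$, and is not asymptotically linear. There exist a sign $\varsigma$, numbers $R_n\geq1$, $D_n\ge n$, $b_n\in\R$, and step functions $H_n:\T\to[-R_n,R_n]$ such that
\[
R_n^{p-1}/D_n\to0,\qquad\langle H_n\rangle=0,\qquad\langle g(H_n)\rangle=\varsigma D_n,
\]
and such that $\tilde g_n(r):=g(r)-b_nr$ satisfies $|\tilde g_n(r)|\le CD_n(1+|r/R_n|^p)$ on $\R$.
\end{lemma}

\begin{proof}
Define
\[
D(R):=\sup_{0<r,r'\le R}\frac{|r'g(r)+rg(-r')|}{r+r'},\qquad b(R):=\frac{g(R)-g(-R)}{2R}.
\]
The function $D$ is continuous and nondecreasing, and $D(R)=o(R^p)$ by \hyp1. It is unchanged when a linear function is subtracted from $g$. At $r=\pm R$ we have $|g(r)-b(R)r|\le D(R)$. Taking $r'=R$, or $r=R$, in the definition of $D$, we deduce that
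\begin{equation}\label{defect}
|g(r)-b(R)r|\le3D(R)\ \text{ for }|r|\le R,\qquad\text{hence}\qquad|b(2R)-b(R)|\le6D(2R)/R .
\end{equation}
If $D(R)=O(R^{p-1})$, then $b(2^j)$ converges at the rate $2^{j(p-2)}$, and $g$ is asymptotically linear. So there are $R_n'\to\infty$ with $D(R_n')/(R_n')^{p-1}\to\infty$.

Let $R_n$ maximize $D(R)/R^p$ on $[R_n',\infty)$, and put $D_n:=D(R_n)$ and $b_n:=b(R_n)$. Then $D_n/R_n^{p-1}\to\infty$, and $D(2^jR_n)\le2^{jp}D_n$ for all $j\ge0$. By \eqref{defect}, $|b(2^jR_n)-b_n|\le C2^{j(p-1)}D_n/R_n$, and the bound on $\tilde g_n$ follows.

Finally, let $(r,r')$ realize $D(R_n)$, and let $H_n$ take the values $r$ and $-r'$ on arcs of measures $r'/(r+r')$ and $r/(r+r')$. Along a subsequence, $\langle g(H_n)\rangle=\pm D_n$ has a constant sign, $R_n\ge1$ and $D_n\ge n$.
\end{proof}

The next lemma will localize the source along the ray.

\begin{lemma}\label{kakeya}
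Let $\sigma_0<\sigma_1$ and $\ell_n:=n^{-1/4}2^{-n}$. For $\iota\in\{0,1\}^n$, set
\[
I_\iota(\sigma):=[0,\ell_n)+\sum_{i=1}^n\iota_i2^{-i}l_i(\sigma),\qquad l_i(\sigma):=\sigma-\sigma_0+\frac{n-i}{\sqrt n}(\sigma_1-\sigma).
\]
If $\sigma\in(\sigma_0,\sigma_1)$, these $2^n$ intervals are pairwise disjoint for $n$ large. If $\sigma\notin[\sigma_0,\sigma_1]$, their union has measure $o(2^n\ell_n)$.
\end{lemma}

\begin{proof}
In the first case, $l_1\ge\dots\ge l_n=\sigma-\sigma_0>0$. If two indices first differ at rank $i$, the distance between the corresponding left endpoints is at least
\[
2^{-i}l_i-\sum_{j>i}2^{-j}l_j\ge2^{-n}(\sigma-\sigma_0),
\]
which exceeds $\ell_n$ for $n$ large.

In the second case, $l_1$ and $l_n$ have opposite signs for $n$ large, and $|l_{i+1}-l_i|\le C/\sqrt n$. So there is $k$ such that $|l_i|\le C(1+i-k)/\sqrt n$ for $i\ge k$. Taking $i=n$ shows that $n-k\to\infty$. The intervals with given $\iota_1,\dots,\iota_k$ lie in one interval of length $C2^{-k}/\sqrt n+\ell_n$. The union therefore has measure at most $C/\sqrt n+2^k\ell_n=o(n^{-1/4})$.
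\end{proof}

\begin{proof}[Proof of Proposition \ref{enlarge} under \hyp1]
\emph{Step 1: the profiles.}
We dilate the intervals of Lemma \ref{kakeya} by a common factor, so that the sum of their lengths is $2\pi h/D_n$, and we keep the notation $I_\iota(\sigma)$. As $D_n\ge n$, they lie in $(-\pi,\pi)$ for all $\sigma\in J$ when $n$ is large. We regard them as arcs of $\T$, and write $I_\iota(\sigma)=I_\iota(0)-s_\iota\sigma$. For $N\in\N$ and $j_\iota:=\lfloor Ns_\iota\rfloor$, let
\[
V_n(\sigma,\theta):=\sum_\iota1_{I_\iota(\sigma)}(\theta_2)\,H_n\Big(N\theta_1+j_\iota\theta_2+\frac{j_\iota^2}{2N}\sigma\Big).
\]
Expand $H_n$ and $1_{I_\iota(0)}$ in Fourier series, with indices $k\ne0$ and $l$. In the term of index $\iota$, the pair $(k,l)$ gives the frequency $(kN,l+kj_\iota)$, with the factor $\exp i\sigma\big(ls_\iota+kj_\iota^2/(2N)\big)$. Now
\[
\frac{(l+kj_\iota)^2}{2kN}-ls_\iota-\frac{kj_\iota^2}{2N}=l\Big(\frac{j_\iota}N-s_\iota\Big)+\frac{l^2}{2kN}\longrightarrow0\qquad\text{as }N\to\infty .
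\]
By Parseval's identity and dominated convergence, $\sup_{\sigma\in J}\|V_n(\sigma)-\mathcal U(\sigma)V_n(0)\|_{L^2(\T^2)}\to0$ as $N\to\infty$, for fixed $n$. Given $\eps_n>0$, we choose $N$ large and truncate the Fourier series of $V_n(0)$. We obtain $W_n\in\WW$ with
\[
\sup_{\sigma\in J}\|W_n(\sigma)-V_n(\sigma)\|_{L^2(\T^2)}\le\eps_n .
\]

At $\sigma=(\sigma_0+\sigma_1)/2$ the arcs are disjoint, so $\langle V_n^2\rangle\le hR_n^2/D_n$ there. Since $\langle W_n^2\rangle$ does not depend on $\sigma$, we get, for $\eps_n$ small,
\begin{equation}\label{L2}
\langle V_n(\sigma)^2\rangle\le2hR_n^2/D_n\qquad\forall\sigma\in J .
\end{equation}
This bound does not involve $N$. We also have $|g(r)-g(r')|\le C(1+|r|+|r'|)|r-r'|$ and $\big||r|^{p-1}-|r'|^{p-1}\big|\le|r-r'|^{p-1}$. So, if $\eps_n$ is small enough, replacing $W_n$ by $V_n$ changes $S_{W_n}$ and $\langle|W_n|^{p-1}\rangle$ by at most $1/n$, uniformly.

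\emph{Step 2: the averages.}
The set where $V_n(\sigma)\ne0$ has measure at most $h/D_n$. By \eqref{L2} and H\"older's inequality,
\[
\sup_{\sigma\in J}\langle|V_n(\sigma)|^{p-1}\rangle\le ChR_n^{p-1}/D_n\to0 .
\]
Fix $z\in Q_T$, and put $\Xi_-:=A_-V_n(\sigma_-,\theta)$ and $\Xi_+:=A_+V_n(\sigma_+,\theta')$. These functions have zero mean, so $S_{V_n}(z)=\langle\tilde g_n(\Xi_--\Xi_+)\rangle$. Let $\Xi$ be $\Xi_-$ or $\Xi_--\Xi_+$, and let $\mathcal E\subset\T^4$ have measure at most $\eta h/D_n$, with $\eta\le2$. Lemma \ref{peaks}, \eqref{L2} and H\"older's inequality give
\begin{equation}\label{sparse}
\langle1_{\mathcal E}|\tilde g_n(\Xi)|\rangle\le CD_n\big(|\mathcal E|+|\mathcal E|^{1-p/2}(h/D_n)^{p/2}\big)\le Ch\,\eta^{1-p/2}.
\end{equation}
Recall that $\tilde g_n(0)=0$ and $p<2$. Taking $\eta=2$ shows that $|S_{V_n}|\le Ch$, with $C$ independent of $a$ and $n$.

By \eqref{after} and Lemma \ref{kakeya}, the set $\{\Xi_+\ne0\}$ has measure $o(h/D_n)$. Hence $S_{V_n}(z)=\langle\tilde g_n(\Xi_-)\rangle+o(1)$ by \eqref{sparse}. We distinguish two cases.
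\begin{itemize}
\item For a.e.\ $z\notin\mathcal B$, either $A_-=0$ or $\sigma_-\notin[\sigma_0,\sigma_1]$. Then $\{\Xi_-\ne0\}$ has measure $o(h/D_n)$, and $S_{V_n}(z)\to0$.
\item If $z\in\mathcal B$ and $a(\Pi z)=1$, then $A_-=1$ and the arcs are disjoint for $n$ large. Hence $\langle\tilde g_n(\Xi_-)\rangle=(h/D_n)\langle g(H_n)\rangle=\varsigma h$.
\end{itemize}
By dominated convergence,
\[
\limsup_{n\to\infty}\|S_{W_n}-\varsigma h1_{\mathcal B}\|_2\le Ch\,\big|\{z\in\mathcal B:a(\Pi z)\ne1\}\big|^{1/2},
\]
which is arbitrarily small for a suitable $a$. Lemma \ref{beam} and Proposition \ref{relax} give $\varsigma h1_{\mathcal B}\in\RR$. If $g$ is odd, the profiles $-W_n$ give the other sign.
\end{proof}

\subsection{Removal of the sign restriction}\label{sec:sign}

\begin{prop}\label{sign}
Assume \hyp1 and \hyp2, and let $c\ge0$ and $\varsigma\in\{-1,1\}$. If $\varsigma S\in\RR$ for all nonnegative $S\in L^2(\OO_c)$, then $L^2(\OO_c)\subset\RR$.
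\end{prop}

\begin{proof}
Replacing $g(r)$ by $-g(-r)$ changes $\RR$ into $-\RR$, so we may take $\varsigma=1$. By Lemma \ref{semigroup}, it is enough to consider $S\in C_c(\OO_c)$. Let $v\in X$. The functions $G(z,r)=g(r)+\eps1_{\OO_c}(z)|r|^p$, $0<\eps\le1$, belong to a common class $\mathcal N(K)$. For some $\eps>0$, \eqref{correct} therefore gives $v'\in v+X_0$ with
\begin{equation}\label{margin}
P(v')+\eps1_{\OO_c}|v'|^p\equiv P(v).
\end{equation}
For this $\eps$, there is $C_\eps$ such that
\begin{equation}\label{young}
|g(r+b)-g(r)|\le\eps|r|^p+C_\eps\,bL(b)^2\qquad\forall r\in\R,\ b\ge0 .
\end{equation}
Indeed, let $M=M(\eps)$ be large. By \hyp2, the first term suffices if $|r|\ge\max(M,b)$, and the second one suffices if $b\ge\max(M,|r|)$. If $|r|,b\le M$, we use that $g$ is locally Lipschitz.

Let $\Theta$ be the first Dirichlet eigenfunction of $\Omega$, normalized by $0<\Theta\le1$. By Hopf's lemma, $\operatorname{dist}(\cdot,\partial\Omega)\le C\Theta$. On $\partial\Omega\setminus\Gamma_0$ we have $\nabla\Theta\cdot\nabla\psi\ge0$. If $x\in\Omega\setminus\omega$ is at distance less than $\eps_0$ from $\partial\Omega$, its nearest boundary points are not in $\Gamma_0$. Consequently
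\[
\nabla\Theta\cdot\nabla\psi\ge-C\Theta\quad\text{on }\Omega\setminus\omega .
\]

Let $\phi$ vanish on $(-\infty,c]$ and solve, on $[c,\infty)$,
\[
\phi''=C_1\big(1+\phi'+\phi L(\phi)^2\big),\qquad\phi(c)=\phi'(c)=0 ,
\]
where $C_1>0$ is to be chosen. The functions $\phi,\phi',\phi''$ are nonnegative, and $(e^{-2C_1s}\phi'(s)^2)'\le2C_1(1+\phi L(\phi)^2)\phi'$. It follows that $\phi'(s)\le Ce^{C_1s}(1+\phi)L(\phi)$. Since the integral in \hyp2 diverges, $\phi$ is globally defined for every $C_1$.

The function $\Phi:=\Theta\,\phi(\psi)$ lies in $W^{2,\infty}(Q_T)\cap X_0$ and vanishes outside $\OO_c$. We compute
\[
\Box\Phi=\Theta\big(\phi''(\psi_t^2-|\nabla\psi|^2)+\phi'\Box\psi\big)-\phi\,\Delta\Theta-2\phi'\nabla\Theta\cdot\nabla\psi .
\]
Using \eqref{spacelike}, $L(\Phi)\le L(\phi)$ and $|S|\le C\Theta$, we obtain on $\OO_c\setminus q_T$
\[
\Box\Phi+C_\eps\Phi L(\Phi)^2+|S|\le\Theta\Big(-c_0\phi''+C_2\big(1+\phi'+\phi L(\phi)^2\big)\Big),
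\]
with $C_2$ independent of $C_1$. We take $C_1:=C_2/c_0$, so that the right-hand side vanishes. By \eqref{margin} and \eqref{young}, the function
\[
S':=1_{Q_T\setminus q_T}\big(P(v)+S-P(v'+\Phi)\big)
\]
is then a nonnegative element of $L^2(\OO_c)$. So $S'\in\RR$. Applying this to $v'+\Phi$, we get $v''\in v+X_0$ with $P(v'')\equiv P(v)+S$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sec:proof}

We need the following global existence result, which is a variant of those in \cite{CKL}.

\begin{lemma}\label{global}
In cases {\rm(a)}, {\rm(b)} and {\rm(c)}, the solutions of \eqref{NL} with $f=0$ are global.
\end{lemma}

\begin{proof}
In cases (b) and (c), the primitives of $g$ are bounded below, and conservation of energy gives the result. In case (a), put $\mathsf E:=2+\|y[t]\|_{\V}^2$ and $\mathsf m:=(4+\|y(t)\|^2_{L^2(\Omega)})^{1/2}$. Conservation of energy gives
\[
\mathsf E\le C+C\int_\Omega(1+y^2)L(|y|)^2 .
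\]
Let $R:=\mathsf E^{p/(p-1)}$. Where $|y|>R$, the integrand is at most $C|y|^{p+1}\le CR^{1-p}|y|^{2p}$, and $R^{1-p}\int_\Omega|y|^{2p}\le C$ by Sobolev's inequality. Hence $\mathsf E\le C\mathsf m^2L(R)^2\le C\mathsf m^2L(\mathsf E)^2$. As $L(\mathsf E)^2\le C\mathsf E^{1/2}$, we get $\mathsf E\le C\mathsf m^4$, and then $\mathsf E\le C\mathsf m^2L(\mathsf m)^2$. Thus $|\mathsf m'|\le\mathsf E^{1/2}\le C\mathsf mL(\mathsf m)$. By \hyp2, both $\mathsf m$ and $\mathsf E$ remain bounded on bounded time intervals.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $y^+$ and $y^-$ be the uncontrolled solutions with $y^+[0]=(u_0,u_1)$ and $y^-[T]=(\hat u_0,\hat u_1)$. Choose $\tau_0>0$ with $\Omega\times[T/2-\tau_0,T/2+\tau_0]\subset\OO_0$. Let $\chi_0(t)$ be smooth, equal to $1$ for $t\le T/2-\tau_0$ and to $0$ for $t\ge T/2+\tau_0$. Then
\[
v:=\chi_0y^++(1-\chi_0)y^-\in X
\]
has the prescribed initial and final states, and $P(v)\in L^2(\OO_0)$. We look for $y\in v+X_0$ with $P(y)\equiv0$. The control is then $f:=P(y)|_{q_T}$.

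\emph{The asymptotically linear case.}
Write $g(r)=br+g_1(r)$, where $|g_1(r)|\le C(1+|r|^{p-1})$ and $p-1<1$. The map $\zeta\mapsto-\mathcal L_b\big(\Box v+bv+g_1(v+\zeta)\big)$ is continuous and compact on $L^2(Q_T)$, and preserves a large ball. By Schauder's theorem it has a fixed point $\zeta\in X_0$, and $y=v+\zeta$ is a solution.

\emph{The other cases.}
It suffices to prove that $L^2(\OO_0)\subset\RR$, for then $-P(v)\in\RR$. We cover the compact set $\mathcal K$ by finitely many of the neighbourhoods $U_*$. Call them $U_i$, with associated points $z_i$ and numbers $\delta_i$, and let $0<\bar\delta\le\min_i\delta_i$.

Suppose that $L^2(\OO_c)\subset\RR$ for some $c>0$; this is trivially true if $c\ge\max_{\overline{Q_T}}\psi$. Let $c':=\max(c-\bar\delta,0)$. If $U_i$ meets $\OO_{c'}$, then $\psi(z_i)+2\delta_i>c$, so Proposition \ref{enlarge} applies at $z_i$. These sets $U_i$ cover $\OO_{c'}\setminus q_T$. By Lemma \ref{semigroup}, $\varsigma S\in\RR$ for every nonnegative $S\in L^2(\OO_{c'})$. In cases (b) and (c) this holds for both signs, and in case (a) we apply Proposition \ref{sign}. Hence $L^2(\OO_{c'})\subset\RR$. After finitely many steps we reach $c'=0$.

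\emph{Convergence of the algorithm.}
We now know that the continuous functional $E$ has a zero in $\A$. By Proposition \ref{local}, every run issued from a small neighbourhood of this zero satisfies
\[
e_k+\|(Y_k,F_k)\|_{\HH}\le(1+C_0)2^{-k}e_0\le2^{-k}\qquad\forall k\in\N.
\]
This neighbourhood contains some $(y^j,f^j)$, so only finitely many runs are abandoned. Along the last run, \eqref{test} never holds, so $(y_k,f_k)$ is bounded in $\HH$ and $e_k\to0$. Proposition \ref{local} applies from some index on and gives the stated convergence. Under \hyps, we have $H^1_0(\Omega)\subset L^{2(1+s+s')}(\Omega)$. The first inequality in \eqref{taylor} then yields $e_{k+1}\le C\|Y_k\|_X^{1+s}\le Ce_k^{1+s}$.
\end{proof}

\begin{remark}
Unless $g$ is asymptotically linear, no topological fixed point theorem is used. The controlled pair is obtained from $v$ by finitely many operations of three kinds: adding one of the functions $w_n$ or $\Phi$, solving a linear control problem, and running \eqref{algo} in the regime of Proposition \ref{local}.
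\end{remark}

\section{Conclusion and further comments}\label{sec:comments}

Under the multiplier condition and \hyp1, the growth condition \hyp2, which excludes blow-up, also ensures exact controllability in every dimension $d\ge2$. We end with some complements.

\paragraph{Sharpness of the growth condition.}
The argument of \cite{Z93} shows that the divergence of the integral in \hyp2 cannot be dispensed with.

\begin{prop}\label{sharp}
Assume that $\Omega\not\subset\overline\omega$. Let $g$ satisfy \hyp1, and $g(r)\le-rL(r)^2$ for large positive $r$, where $L$ is a gauge with $\int_1^\infty\frac{dr}{rL(r)}<\infty$. Then \eqref{NL} is not exactly controllable in any time.
\end{prop}

\begin{proof}
Take a ball $B(x_1,r_1)\subset\Omega\setminus\overline\omega$, and $(u_0,u_1)=(0,M)$ with $M$ a large constant. The solution of $\phi''+g(\phi)=0$, $\phi(0)=0$, $\phi'(0)=M$ satisfies $\phi'^2\ge M^2-C+\frac12\phi^2L(\phi/2)^2$. It therefore blows up at a time $t_M$, and $t_M\to0$ as $M\to\infty$. Choose $M$ with $t_M<\min(r_1,T)$. By finite speed of propagation, whatever the control, $y(x,t)=\phi(t)$ for $t<t_M$ and $|x-x_1|<r_1-t$. So no solution exists on $[0,T]$.
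\end{proof}

In particular, if \hyp0 holds and $\Omega\not\subset\overline\omega$, the equation with $g(r)=\pm r\ln^q(2+|r|)$, $q\ge0$, is exactly controllable in time $T$ if and only if the sign is $+$ or $q\le2$.

\paragraph{Comparison with Theorem \ref{thLM}.}
Let $d\in\{2,3\}$, and let $g'$ be uniformly H\"older continuous with exponent $s$. Then $|g'(r)|\le|g(r+b)-g(r)|/b+Cb^s$ for all $b>0$. The choice $b=(1+|r|)^{1/2}$ shows that \hyp2 implies \hyp1. In the setting of Theorem \ref{thLM}, no growth assumption on $g'$ is therefore needed beyond \hyp2.

\paragraph{The whole subcritical range in dimension three.}
For $3<p<5$, the potential $g'(y)$ is not covered by Proposition \ref{linear}. We still obtain a uniform time, at the price of a factor three.

\begin{prop}\label{subcritical}
Let $d=3$ and $3<p<5$. Assume \hyp0, that $g(0)=0$, and that $g'(r)/|r|^{p-1}$ has a finite positive limit as $|r|\to\infty$. Then \eqref{NL} is exactly controllable in time $3T$, solutions being understood in the class of finite energy solutions lying in $L^5L^{10}$.
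\end{prop}

\begin{proof}
We replace $L^2(Q_T)$ by $L^1L^2$ in the definition of $X$, and take $Z:=L^5L^{10}$. By \eqref{strich} and interpolation, $X$ embeds in $Z$, and compactly in $L^pL^{2p}$. For $G\in\mathcal N(K)$ and an interval $I\subset(0,T)$, H\"older's inequality gives
\[
\|G(\cdot,u)-G(\cdot,u')\|_{L^1(I;L^2)}\le C|I|^{1-p/5}(1+\|u\|_Z+\|u'\|_Z)^{p-1}\|u-u'\|_{L^5(I;L^{10})}.
\]
With \eqref{strich}, this gives local well-posedness, and uncontrolled solutions are global by conservation of energy. By contraction on finitely many short intervals, it also gives the following substitute for \eqref{correct}. If $\|v\|_Z\le M$ and $e:=\|\Box v+G(\cdot,v)-B\|_{L^1L^2}\le\delta(K,M)$, then the solution of $\Box v'+G(\cdot,v')=B$ with $v'[0]=v[0]$ exists on $[0,T]$, and $\|v'-v\|_X\le C(K,M)e$.

Let $\RR'$ be the set of $S\in L^1L^2$ such that, for all $v\in X$ and $\eps>0$, there are $v'\in X$ and $f\in L^2(q_T)$ with
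\[
P(v')=P(v)+S+f1_\omega,\qquad v'[0]=v[0],\qquad\|v'[T]-v[T]\|_{\V}\le\eps .
\]
In Lemma \ref{semigroup} and Proposition \ref{relax}, the residuals to which \eqref{correct} is applied are arbitrarily small, for fixed $K$ and $M$. Both proofs therefore apply to $\RR'$, with the substitute above and with residuals measured in $L^1L^2$. In the second proof, $L^{2p}(Q_T)$ is replaced by $L^pL^{2p}$, the sequence $\rho_n$ tends weakly to $0$ in $L^1L^2$, and $\mathcal L_0$ is bounded on this space by Proposition \ref{linear}.

Sections \ref{sec:beams} and \ref{sec:power} use no upper bound on $p$. The induction of Section \ref{sec:proof} thus gives $L^2(\OO_0)\subset\RR'$. Since $\RR'$ is closed in $L^1L^2$, it contains $-P(v)$ for the function $v$ of that section. Hence \eqref{NL} is approximately controllable in $\V$ in time $T$.

Next, any two small states can be joined exactly in time $T$. Indeed, let $v\in X$ be small and have these end states. By \eqref{struct}, $|g'(r)-g'(0)|\le\eta+K(\eta)|r|^{p-1}$. So $\zeta\mapsto-\mathcal L_{g'(0)}\big(\Box v+g(v+\zeta)-g'(0)\zeta\big)$ is a contraction on a small ball of $X_0$, and its fixed point gives the trajectory $v+\zeta$.

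We now steer the initial state to a small state on $(0,T)$. By time reversal, some small state can be steered to the target on $(2T,3T)$. We join these two small states on $(T,2T)$.
\end{proof}

\paragraph{Limitations.}
We assume a smooth boundary, whereas \cite{LM} requires only $C^{1,1}$ regularity; we need it mainly to reflect the beams. Hypothesis \hyp1 is much weaker than the conditions on $g'$ in the constructive results of \cite{LM,CLM}, but the existence results below the exponent $3/2$ need no condition on $g'$.

We do not prove that \eqref{algo} converges from every initial guess without restarts. The restarts amount to a search for the basin of Proposition \ref{local}, and we give no bound on their number or on the size of the control. Finally, the method needs $d\ge2$, and it does not cover the case where \hyp0 is replaced by the geometric control condition.

\appendix
\section{Appendix: controllability of the linearized wave equation}\label{app}

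Quantitative forms of the next result are given in \cite{FYZ,DZZ}. We derive the qualitative form that we need from two facts, both valid under \hyp0. Put $\boldsymbol H:=L^2(\Omega)\times H^{-1}(\Omega)$.

First, for $T'>2\max_{\overline\Omega}|x-x_0|$, the solutions of $\Box\phi=0$ with Dirichlet conditions satisfy \cite[Chapter VII]{Lions}
\begin{equation}\label{obs0}
\|\phi[0]\|_{\boldsymbol H}\le C\|\phi\|_{L^2(\omega\times(0,T'))}.
\end{equation}
Second, there is a smooth weight $\varpi$ on $\overline{Q_T}$ such that, for all large $\Lambda$ and all $\phi\in X$ vanishing in $q_T$,
\begin{equation}\label{carleman}
\Lambda\|e^{\Lambda\varpi}\nabla\phi\|_2^2+\Lambda^3\|e^{\Lambda\varpi}\phi\|_2^2\le C\|e^{\Lambda\varpi}\Box\phi\|_2^2 .
\end{equation}
This is the Carleman estimate of \cite{BBE}, see also \cite[Proposition 1]{CLM}; its boundary term vanishes for such $\phi$.

\begin{prop}\label{linear}
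Let $q\ge d$, $q>2$ and $d<\tilde q<\infty$, and assume that $\|A\|_{L^\infty L^q}+\|A\|_{L^2L^{\tilde q}}\le M$. For every $B\in L^1L^2$ there is $F\in L^2(q_T)$ such that the solution of
\[
\Box Y+AY=B+F1_\omega\ \text{ in }Q_T,\qquad Y=0\ \text{ on }\Sigma_T,\qquad Y[0]=0
\]
satisfies $Y[T]=0$. The control of minimal norm and the associated solution $Y=:\mathcal L_AB$ depend linearly on $B$, and
\[
\|F\|_{L^2(q_T)}+\sup_{t\in[0,T]}\|Y[t]\|_{\V}\le C(M)\|B\|_{L^1L^2}.
\]
If $B\in L^2(Q_T)$, then $\|(Y,F)\|_{\HH}\le C(M)\|B\|_2$.
\end{prop}

\begin{proof}
Multiplication by $A(\cdot,t)$ is bounded from $H^1_0(\Omega)$ to $L^2(\Omega)$ and from $L^2(\Omega)$ to $H^{-1}(\Omega)$. By duality and energy estimates, it suffices to prove that
\[
\|\phi[0]\|_{\boldsymbol H}\le C(M)\|\phi\|_{L^2(q_T)}
\]
for the solutions of $\Box\phi+A\phi=0$ with Dirichlet conditions. Write $\phi=\phi^0+\phi^1$, where $\Box\phi^0=0$ and $\phi^1[0]=0$. Let $H_s:=D((-\Delta)^{s/2})$ and $\delta:=1-d/\tilde q$. For $0\le s\le1-\delta$, the inequalities of Sobolev and H\"older show that multiplication by an element of $L^{\tilde q}(\Omega)$ maps $H_s$ to $H_{s+\delta-1}$. Hence
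\begin{equation}\label{gain}
\phi\in L^\infty(0,T;H_s)\ \Longrightarrow\ \phi^1\in C([0,T];H_{s+\delta})\cap C^1([0,T];H_{s+\delta-1}),
\end{equation}
with the corresponding bound.

Suppose that the inequality fails. There are then potentials $A_n$ and solutions $\phi_n$ with $\|\phi_n[0]\|_{\boldsymbol H}=1$ and $\phi_n\to0$ in $L^2(q_T)$. By \eqref{gain} with $s=0$, a subsequence of $\phi_n^1$ converges in $L^2(Q_T)$. By \eqref{obs0}, $\phi_n[0]$ then converges in $\boldsymbol H$, so $\phi_n$ converges in $L^2(Q_T)$ to some $\phi$. We may also assume that $A_n$ converges weakly to some $A$ satisfying the same bounds. Then $\Box\phi+A\phi=0$, $\|\phi[0]\|_{\boldsymbol H}=1$, and $\phi=0$ in $q_T$.

We claim that $\phi\in X$. Assume that $\phi\in L^\infty(0,T;H_s)$ with $0\le s\le1-\delta$. By \eqref{gain} and interpolation, $\phi^1$ is H\"older continuous with exponent $s+\delta$ from $[0,T]$ to $L^2(\Omega)$. Since $\phi^0=-\phi^1$ in $q_T$, inequality \eqref{obs0} with $T'<T$, applied to $\phi^0(\cdot+h)-\phi^0$, gives
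\[
\|\phi^0[h]-\phi^0[0]\|_{\boldsymbol H}\le Ch^{s+\delta}\quad\text{for small }h>0 .
\]
By spectral decomposition, $\phi^0[0]\in H_{s_1}\times H_{s_1-1}$ for all $s_1<s+\delta$, and also for $s_1=1$ if $s+\delta=1$. Thus $\phi\in L^\infty(0,T;H_{s_1})$. Starting from $s=0$, we reach $s=1-\delta$ in finitely many steps, and the claim follows.

Finally, $\|e^{\Lambda\varpi}\Box\phi\|_2=\|Ae^{\Lambda\varpi}\phi\|_2\le CM\|\nabla(e^{\Lambda\varpi}\phi)\|_2$. For $\Lambda$ large, \eqref{carleman} gives $\phi=0$, which is a contradiction.
\end{proof}

\end{document}
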